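# The filling radius of compact Lie groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper determines the filling radius of every compact simply connected Lie group with a bi-invariant metric. When the largest sectional curvature is 1, it equals $\frac12\arccos(-\frac14)$, whatever the group and the coefficients. The proof gives the exact scale at which the Vietoris–Rips filtration first changes homotopy type for all compact connected Lie groups and for several further families of locally symmetric spaces, among them Lens spaces.

## 1. Introduction

At small scales, the Vietoris–Rips complex of a closed Riemannian manifold $M$ has the homotopy type of $M$. Two critical radii describe how this picture ends. The *homotopical radius* $\mathrm{Rad}_{\rm htpy}(M)$ is half the scale at which the homotopy type first changes. Gromov's *filling radius* $\mathrm{Rad}_{\rm fill}(M)$ is half the scale at which the fundamental class dies.

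These numbers are the geometric input needed to turn persistent invariants into Gromov–Hausdorff estimates, as Medina-Mardones and Zhou do for cohomology operations [MZ25]. Few exact values are known, and the classical ones, due to Katz, concern symmetric spaces of rank one. In this paper we compute both radii in arbitrary rank. Throughout,
$$\zeta_m=\arccos\Big(\frac{-1}{m+1}\Big).$$

**Filling radii.** Our main result, proven in §5.2, is the following.

**Theorem 1.** *Let $G$ be a nontrivial compact simply connected Lie group with a bi-invariant metric of largest sectional curvature $1$. Over any nonzero coefficient ring,*
$$\mathrm{Rad}_{\rm fill}(G)=\mathrm{Rad}_{\rm htpy}(G)=\tfrac12\arccos\big(-\tfrac14\big).$$

Thus $\mathrm{SU}(n)$, $\mathrm{Spin}(n)$, $\mathrm{Sp}(n)$ and the five exceptional groups all have the filling radius of the unit 3-sphere, although their diameters are unbounded.

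**Homotopical radii.** The difficult half of Theorem 1 is the lower bound. It is a case of the next result, proven in §5.1. Let $\mathrm{sys}(M)\in(0,\infty]$ be the length of a shortest noncontractible loop.

**Theorem 2.** *Let $M$ be a closed connected Riemannian manifold of largest sectional curvature $1$ whose universal cover appears in the following table.*

| Universal cover | $m$ |
|---|---|
| a Lie group with a bi-invariant metric | 3 |
| a quaternionic Grassmannian | 4 |
| $\mathrm{SU}(2n)/\mathrm{Sp}(n)$, $n\ge2$ | 5 |
| the Cayley plane | 8 |
| $E_6/F_4$ | 9 |
| the round sphere $\mathbb S^m$, $m\ge3$ | $m$ |

*Then*
$$\mathrm{Rad}_{\rm htpy}(M)=\min\Big\{\frac{\zeta_m}2,\ \frac{\mathrm{sys}(M)}6\Big\}.$$

The main tool is a comparison inequality for triangles in symmetric spaces (§4). It shows that if two long geodesics from a point spread widely at first and yet end close together, then their *initial* plane has large curvature. The root system prevents this from happening on average (§3).

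**Further spaces.** Let $\mathrm L^n_p$ be the quotient of the sphere $\mathbb S^{2n+1}(2)$ of radius 2 by the $p$-th roots of unity, where $n\geq 1$ and $p$ is prime.

**Theorem 3.**

1. *With largest curvature $1$, the space $\mathrm{SU}(2n)/\mathrm{Sp}(n)$, $n\ge2$, has filling radius $\zeta_5/2$ over any nonzero ring.*
2. *With the Frobenius metric, $\mathrm{Rad}_{\rm fill}(\mathrm U(n);\mathbb Z)=\pi/3$ for $n\ge2$, and $\mathrm{Rad}_{\rm fill}(\mathrm{SO}(n);\mathbb F_2)=\sqrt2\,\pi/3$ for $n\ge3$.*
3. *Over $\mathbb F_p$, the homotopical radius, the filling radius and the homological radii in odd degrees at most $2n+1$ of $\mathrm L_p^n$ all equal $2\pi/(3p)$.*

Part (3) decides two conditions left open in [MZ25]. The monotonicity of $\mathrm{Rad}_{\rm fill}(\mathrm L^n_p)$ in $n$ assumed there holds. Their first desideratum, $\mathrm{Rad}_{\rm htpy}(\mathrm L^n_p)\ge\zeta_{2n+1}/2$, fails for every odd $p$, since $2\pi/9<\pi/4$. In §5.3 we obtain a Gromov–Hausdorff estimate from an odd prime operation on a Lie group instead.

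Our method is not sharp for symmetric spaces whose highest root has multiplicity one, such as complex Grassmannians. We also do not determine the filling radius of every group with nontrivial fundamental group.

## Related work

**Critical radii.** The filling radius was introduced in [Gro83]. Katz computed it for spheres and real projective spaces, and bounded it for the other projective spaces [Kat83]. He later computed the rational filling radius of $\mathbb{CP}^n$ [Kat91b], and our upper bounds follow his idea of filling a family of round spheres. The link with Vietoris–Rips complexes and the homotopical radius of spheres are in [LMO24]. In higher rank, the Jung theorem for upper curvature bounds [LS97] gives a threshold depending on the full dimension, namely $\zeta_{\dim M}$. To our knowledge, neither radius was known for a simply connected simple group other than $\mathrm{SU}(2)$.

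**Diameter descent.** Katz related changes of homotopy type to critical configurations of the diameter, and the term *held* is his [Kat89, Kat91a]. Mémoli and Wang recently proved a general deformation theorem of this kind [MW26]. Proposition 2.3.2 also follows from their work, and we include a short direct proof.

**Commutator inequalities.** Lemma 3.2.1 is a root-theoretic form of the DDVV inequality and its relatives [GT08, Lu11, Ge14], and its proof is modelled on Lu's. Averaging a two-point inequality against positive definite kernels is the method of [DGS77].

## 2. Critical radii and Vietoris–Rips filtrations

In this section we recall the definitions and give one criterion for upper bounds and one for lower bounds.

### 2.1. Definitions

Let $M$ be a closed connected Riemannian manifold. It embeds isometrically in $\mathrm L^\infty(M)$ by $y\mapsto d_y=d(y,\cdot)$. Let $\mathrm U_r(M)$ be the open $r$-neighborhood of the image.

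- $\mathrm{Rad}_{\rm htpy}(M)$ is the supremum of the $r$ such that $M\to \mathrm U_{r'}(M)$ is a homotopy equivalence for all $r'<r$.
- $\mathrm{Rad}_{\rm fill}(M)$ is the infimum of the $r$ such that $[M]$ vanishes in $\mathrm U_r(M)$.
- The homological radius in degree $j$ is the infimum of the $r$ such that $\mathrm H_j(M)\to \mathrm H_j(\mathrm U_r(M))$ is not injective.

The first is a lower bound for the others.

Let $\mathrm{VR}_r(M)$ be the complex of finite subsets of diameter less than $r$. There is a homotopy equivalence $\mathrm{VR}_{2r}(M)\simeq \mathrm U_r(M)$, natural in $r$, and $M\to \mathrm U_r(M)$ is a homotopy equivalence for small $r$ ([LMO24, Theorem 4.1], [Hau95]).

### 2.2. Families of spheres

**2.2.1. Lemma.** *Let $B$ be compact, and let $\Phi\colon B\times\mathbb S^m(\varrho)\to M$ be continuous and $1$-Lipschitz in the second variable. If $r>\varrho\,\zeta_m/2$, then $\Phi$ extends to a map $B\times D^{m+1}\to \mathrm U_r(M)$.*

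*Proof.* Assume $\varrho=1$. We first recall Katz's contraction of $\mathbb S^m$ in $\mathrm U_r(\mathbb S^m)$. Let $A$ be the vertex set of an inscribed regular simplex and put $g=d(\cdot,A)+\zeta_m/2$. For $y\in\mathbb S^m$, let $f_t$ be the pointwise median of $d_y-t$, $g$ and $d_y+t$. Then $f_0=d_y$ and $f_{2\pi}=g$.

For $t\le\zeta_m/2$ we have $\|f_t-d_y\|\le\zeta_m/2$. If $a\in A$ is nearest to $y$, then $\|g-d_a\|\le\zeta_m/2$ and $\|d_y-d_a\|\le\zeta_m$. Hence $\|f_t-d_a\|\le\zeta_m/2$ for $t\ge\zeta_m/2$.

Now send $(b,f)\in B\times \mathrm L^\infty(\mathbb S^m)$ to the function
$$z\mapsto\inf_y\big(f(y)+d(\Phi(b,y),z)\big).$$
This assignment is continuous, is $1$-Lipschitz in $f$, and sends $(b,d_y)$ to $d_{\Phi(b,y)}$. Composing it with the contraction gives the extension. ∎

**2.2.2. Lemma.** *Let the group $S=\mathbb S^m(\varrho)$, $m\in\{1,3\}$, act smoothly and freely on an oriented $M$, with $1$-Lipschitz orbit maps. Suppose that some class in $\mathrm H^m(M;R)$ restricts to a generator on an orbit. Then the image of the Gysin transfer $\mathrm H_*(M/S;R)\to \mathrm H_{*+m}(M;R)$, which contains $[M]$, vanishes in $\mathrm U_r(M)$ for $r>\varrho\,\zeta_m/2$.*

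*Proof.* By the Leray–Hirsch theorem, the projection $\pi\colon M\to M/S$ is onto in homology. The action $\Phi\colon M\times S\to M$ is a map of $S$-bundles covering $\pi$. So the transfer of $\pi_*c$ is $\pm\Phi_*(c\times[S])$, and Lemma 2.2.1 applies with $B=M$. ∎

### 2.3. Held configurations

**2.3.1.** A *held configuration of size $d$* consists of a point $o$, finitely many unit vectors $v_i\in T_oM$, and weights $\mu_i\ge0$ of sum 1, such that
$$\sum_i\mu_iv_i=0\qquad\text{and}\qquad d\big(\exp_o(dv_i),\exp_o(dv_j)\big)\le d\quad\text{for all }i,j.$$

**2.3.2. Proposition.** *Let $r_0$ be at most the injectivity radius of $M$. If $M$ has no held configuration of size $d\in(0,r_0)$, then $\mathrm{Rad}_{\rm htpy}(M)\ge r_0/2$.*

*Proof.* It suffices to show that $\mathrm{VR}_r(M)\to\mathrm{VR}_{r'}(M)$ is a homotopy equivalence whenever $r<r'$ are close enough to a given $d\in(0,r_0)$.

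By Carathéodory's theorem and compactness, every small $\epsilon>0$ has the following property. If $B$ is finite and $\operatorname{diam}(B\cup\{o\})\le d+\epsilon$, then the unit vectors pointing from $o$ to those $y\in B$ with $d(o,y)\ge d-\epsilon$ have convex hull at distance at least $\epsilon$ from $0$. Some unit vector therefore has inner product at least $\epsilon$ with all of them.

Move $o$ in this direction through a small distance $h<\epsilon/2$, chosen independently of $o$ and $B$. The distances to these points drop by at least $\epsilon h/2$, and the distances to the other points of $B$ stay below $d-\epsilon/2$. So for $r<r'$ close to $d$ we have:

$(*)$ If $\operatorname{diam}(B\cup\{o\})<r'$, there is $z\ne o$ with $d(z,o)<r/2$ and $d(z,y)<r$ for all $y\in B$.

For a finite set $F\subset M$, let $X_F$ be the flag complex on $M$ whose edges are all pairs at distance less than $r$, together with the pairs in $F$ at distance less than $r'$. Then $X_\emptyset=\mathrm{VR}_r(M)$, and the directed union of the $X_F$ is $\mathrm{VR}_{r'}(M)$.

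By $(*)$, the link of any vertex $o$ in $X_F$ is covered by the closed stars of the vertices $z\neq o$ with $d(z,o)<r/2$. These vertices are pairwise adjacent, so every finite intersection of their stars is a cone. By the nerve theorem, the link is contractible.

Deleting $o$ therefore preserves the homotopy types of both $X_F$ and $X_{F\cup\{o\}}$, and it leaves the same complex in the two cases. Thus $X_F\to X_{F\cup\{o\}}$ is a homotopy equivalence, and the claim follows by passing to the union. ∎

## 3. Symmetric spaces and curvature averages

### 3.1. Roots and Helgason spheres

**3.1.1.** Let $X$ be a simply connected symmetric space with sectional curvatures in $[0,1]$. Its injectivity radius is at least $\pi$, because its cut locus is its first conjugate locus [Cri62]. Write
$$R_v=R(\cdot,v)v,\qquad K(v,v')=\langle R_vv',v'\rangle .$$
If $v$ is tangent to a maximal flat, the nonzero eigenvalues of $R_v$ are among the numbers $\alpha(v)^2$, where $\alpha$ runs over the positive restricted roots with their multiplicities. In this normalization $|\alpha|\le1$.

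We say that $X$ has *type $3$* if it is a Lie group with a bi-invariant metric, in which case all multiplicities are 2. For $m\ge4$, we say that $X$ has *type $m$* if the highest root of each irreducible factor has multiplicity at most $m-1$.

**3.1.2.** Each universal cover in Theorem 2 has type $m$ and contains a totally geodesic unit sphere $\mathbb S^m$ [Hel66]. This sphere is not null-homotopic.

For a group, it is the long root subgroup $\mathrm{SU}(2)$ of a simple factor of largest curvature, and it generates $\pi_3$ of that factor. In the next four rows of the table it is the bottom cell, respectively $\mathbb{HP}^1$, $\mathrm{SU}(4)/\mathrm{Sp}(2)$, $\mathbb{OP}^1$ and $\mathrm{Spin}(10)/\mathrm{Spin}(9)$. See [BS58, Con65, MT91].

### 3.2. Averages

Let $v_i$ be unit vectors at one point of $X$, with weights $\mu_i\ge0$ of sum 1. For a function of two vectors put $\mathbb E f=\sum_{i,j}\mu_i\mu_jf(v_i,v_j)$. We abbreviate $x=\langle v,v'\rangle$.

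**3.2.1. Lemma.** *If $X$ has type $m$, then $2\,\mathbb EK\le1+(m-2)\,\mathbb Ex^2$.*

*Proof.* We first show that for each unit vector $v$, the positive part of $2R_v-1$ has trace at most $m-1$.

Let $\alpha_1,\dots,\alpha_k$ be the roots with $\alpha_i(v)>1/\sqrt2$. Each makes an angle less than $\pi/4$ with $v$, so they are pairwise acute and belong to one irreducible factor. Since $|\alpha_i|^2>1/2$, they are longest roots of that factor. Hence they have multiplicity at most $m-1$ and meet pairwise at the angle $\pi/3$. The top eigenvalue of their Gram matrix is at most $(k+1)/2$, so $\sum_i(2\alpha_i(v)^2-1)\le1$. This proves the trace bound.

Let $e_a$ be an orthonormal eigenbasis of $\sum\mu_i\,v_i\otimes v_i$, with eigenvalues $\lambda_a$. Then $\sum\lambda_a=1$ and $\sum\lambda_a^2=\mathbb Ex^2$. By the trace bound, the symmetric matrix $T_{ab}=\max\{2K(e_a,e_b)-1,0\}$ has row sums at most $m-1$. Since $K$ is a quadratic form in each variable,
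$$2\,\mathbb EK=2\sum_{a\ne b}\lambda_a\lambda_bK(e_a,e_b)\le\sum_{a\neq b}\lambda_a\lambda_b(1+T_{ab})\le1-\mathbb Ex^2+(m-1)\,\mathbb Ex^2.\qquad∎$$

**3.2.2. Lemma.** *If $X$ has type $3$, then $\mathbb E\big(x(x^2+K)\big)\ge0$.*

*Proof.* Let $e_k$ be an orthonormal basis of the Lie algebra and put $\Omega=\sum_k\operatorname{ad}e_k\otimes\operatorname{ad}e_k$. Since $K(v,v')=\frac14|[v,v']|^2$,
$$x^2+K=\big\langle(1+\tfrac14\Omega)(v\otimes v),\ v'\otimes v'\big\rangle .$$
The operator $\Omega$ is supported on the summands $\mathfrak g_i\otimes\mathfrak g_i$, where $\mathfrak g_i$ is a simple ideal. Let $\theta$ be the highest weight of the adjoint representation of $\mathfrak g_i$. The curvature bound says $|\theta|^2\le4$.

Let $C(\lambda)$ denote the Casimir eigenvalue. On the component of highest weight $\lambda$, the operator $\Omega$ equals
$$C(\theta)-\tfrac12C(\lambda)\ \ge\ C(\theta)-\tfrac12C(2\theta)=-|\theta|^2 .$$
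So $x^2+K$ is a positive semidefinite kernel, and so is its product with $x$. ∎

## 4. Triangle comparison

### 4.1. Statement and notation

**4.1.1. Theorem.** *Let $X$ be as in §3.1.1, let $m\ge3$, and put $s=\zeta_m$. Let $v,v'\in T_oX$ be unit vectors with $d(\exp_o sv,\exp_o sv')\le s$. Put $x=\langle v,v'\rangle$ and $K=K(v,v')$. Then*
$$2K\ge1-(m-1)x+(m-2)x^2\qquad\text{if }m\ge4,\tag{1}$$
$$(3-x)K\ge(1-x)(\tfrac12-x)(3+x)\qquad\text{if }m=3.\tag{2}$$

The proof has three steps, carried out in §4.2, §4.3 and §4.4.

- (a) We bound how fast the curvature of the triangle can grow along one side.
- (b) We integrate this bound, which proves (1).
- (c) We retain a term discarded in (b), which proves (2).

**4.1.2.** Both inequalities are equalities when $v=v'$, so assume $v\ne v'$. For $t\in[0,s]$ put
$$y=\exp_o(sv),\qquad c(t)=\exp_o(tv'),\qquad \rho(t)=d(y,c(t)).$$
Dots denote derivatives in $t$. We have $\rho\le\min\{s+t,2s-t\}\le 3s/2<\pi$.

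Suppose that for some $t$ we had $y=c(t')$ with $t'\in\mathbb R$ and $|t-t'|=\rho(t)$. Geodesics of length at most $\pi$ minimize, so this equality would persist on all of $[0,s]$. That forces $t'=s$ and $v=v'$.

Hence $\rho$ is positive and smooth, and the unit vector $u$ pointing from $c(t)$ to $y$ spans a plane $P$ with $\xi=\dot c$. Let $\sigma\in[0,1]$ be the sectional curvature of $P$, and put
$$\gamma=\langle u,\xi\rangle,\qquad q=1-\gamma,\qquad a=\sigma(1+\gamma),\qquad b=(1-\sigma)(1+\gamma).$$
Then $\dot\rho=q-1$. The initial values satisfy $a_0+b_0=1+x$ and $K=(1-x)a_0$.

### 4.2. Growth of curvature

**4.2.1. Lemma.** *We have $(1-\gamma^2)\cot\rho\le\ddot\rho\le(1-\gamma^2)/\rho$, and*
$$\dot a\le-qa\cot\rho,\qquad \dot a+\dot b\le-q\Big(a\cot\rho+\frac b\rho\Big).\tag{3}$$

*Proof.* Write $\xi=\gamma u+nw$, where $n=\sqrt{1-\gamma^2}$ and $w\perp u$ is a unit vector. On $u^\perp$, the Hessian of the distance to $y$ is $h(R_u)$, where
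$$h(k)=\sqrt k\cot(\rho\sqrt k)=\frac1\rho-\sum_{j\ge1}\frac{2\rho k}{j^2\pi^2-\rho^2k}.$$
This function is decreasing and concave on $[0,1]$.

Regard $k$ as a random variable distributed according to the spectral measure of $R_u$ at $w$. Its mean is $\sigma$. Let $\bar h$ be the mean of $h(k)$. Then
$$\dot u=-n\,h(R_u)w,\qquad \ddot\rho=-\dot\gamma=n^2\bar h,\qquad \sigma\cot\rho+\frac{1-\sigma}\rho\le\bar h\le\frac1\rho .$$
This gives every claim except the first inequality of (3). That inequality is equivalent to
$$\dot\sigma\le(1-\gamma)\,\sigma H,\qquad\text{where }H=\bar h-\cot\rho.\tag{4}$$

Let $z=(h(R_u)-\bar h)w$, which is orthogonal to $P$. The unit vector $\nu=(u-\gamma\xi)/n$ satisfies $\dot\nu=-z$ and $R(\nu,\xi)=-R(w,u)$. Since $R$ and $\xi$ are parallel,
$$\dot\sigma=2\langle R(w,u)\xi,z\rangle=2(-\gamma C+nD),$$
where
$$C=-\langle R(w,u)u,z\rangle=-\operatorname{Cov}(k,h),\qquad D=\langle R(w,u)w,z\rangle .$$
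If $\sigma=1$, then $z=0$ and (4) holds. Assume $\sigma<1$.

For any orthonormal basis $e,e^*$ of $P$ we have $R(w,u)e=\pm R_ee^*$. This vector has squared length at most $\sigma$, because $0\le R_e\le1$. Its component in $P$ has length $\sigma$. So the map $e\mapsto (R(w,u)e)^{\perp}$ from $P$ to $P^\perp$ has squared norm at most $\sigma(1-\sigma)$, and
$$C^2+D^2\le\sigma(1-\sigma)|z|^2=\sigma(1-\sigma)\operatorname{Var}(h).$$

The function
$$\varphi(k)=h(k)-\cot\rho-\frac{H}{1-\sigma}(1-k)$$
is concave, vanishes at $1$, and has mean zero. Choose $k_0\in[0,1]$ so that $\varphi\le0$ to the left of $k_0$ and $\varphi\ge0$ to its right. As $h$ decreases, $(h-h(k_0))\varphi\le0$. Hence $\operatorname{Cov}(h,\varphi)\le0$, which reads $(1-\sigma)\operatorname{Var}(h)\le HC$.

Therefore $C^2+D^2\le\sigma HC$. This says that $(C,D)$ lies in the disk of radius $\sigma H/2$ centered at $(\sigma H/2,0)$. Since $\gamma^2+n^2=1$, the maximum of $2(-\gamma C+nD)$ on this disk is $(1-\gamma)\sigma H$. This proves (4). ∎

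### 4.3. Integration

**4.3.1.** Put $\tau=s-t$ and $\ell=\rho+\tau$, so that $\dot\ell=-(a+b)<0$. The function $\ell$ starts at $2s$ and reaches $s$ at some time $t_1\le s$. We work on $[0,t_1]$.

For a $C^1$ function $\psi(t)$ with $0\le\psi\rho\tau\le\sin\rho\sin\tau$, let
$$L_\psi=\cos\ell-\cos s+a\sin\rho\sin\tau+\psi\, b\rho\tau .$$
Multiply the two inequalities (3) by $\sin\rho\sin\tau-\psi\rho\tau$ and $\psi\rho\tau$, respectively, and add. This gives
$$\dot a\sin\rho\sin\tau+\psi\dot b\rho\tau\le-q(a\cos\rho\sin\tau+\psi b\tau),$$
and consequently
$$\dot L_\psi\le b\,(\sin\ell-\ell\psi+\rho\tau\dot\psi).\tag{5}$$

**4.3.2.** Write $\operatorname{sinc}r=(\sin r)/r$. For $\ell\in[s,2s]$ define
$$N(\ell)=\frac{\ell^2-s^2}2,\qquad\chi(\ell)=\frac{\cos s-\cos\ell}{N(\ell)}=\operatorname{sinc}\frac{\ell+s}2\ \operatorname{sinc}\frac{\ell-s}2 .$$
The function $\chi$ is positive and decreasing, and $\sin\ell-\ell\chi=\chi'N$.

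The difference $\rho-\tau$ increases from $0$ and never exceeds $\rho(s)\le s$. Since $\operatorname{sinc}$ is log-concave on $[0,\pi)$, it follows that $\chi(\ell)\le\operatorname{sinc}\rho\,\operatorname{sinc}\tau$. So (5) applies to $\psi=\chi(\ell)-\eta(t)$ whenever $0\le\eta\le\chi(\ell)$, and it becomes
$$\dot L_{\chi-\eta}\le b\,\big(\chi'(\ell)\,\Gamma+\ell\eta-\rho\tau\dot\eta\big),\qquad\text{where }\ \Gamma=N(\ell)-\rho\tau(a+b).\tag{6}$$

**4.3.3. Lemma.** *We have $L_\chi\ge0$ on $[0,t_1]$.*

*Proof.* Wherever $L_\chi<0$, we have
$$\chi\rho\tau(a+b)\le a\sin\rho\sin\tau+\chi b\rho\tau<\chi N.$$
There $\Gamma>0$, so $\dot L_\chi\le0$ by (6) with $\eta=0$. A negative value would therefore persist until $t_1$. But $L_\chi(t_1)\ge0$, since $\ell(t_1)=s$. ∎

**4.3.4.** *Proof of (1).* We have $(\cos s-\cos2s)/\sin^2s=1-1/m$. So $L_\chi(0)\ge0$ says
$$a_0+\tfrac23\big(1-\tfrac1m\big)b_0\ge1-\tfrac1m.\tag{7}$$
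As $a_0+b_0=1+x$, this is $mx+1\ge\frac{m+2}3b_0$. For $m\ge4$ the right side is at least $2b_0$. Multiplying by $1-x$ and using $(1-x)b_0=1-x^2-K$ gives (1). ∎

### 4.4. The case of groups

Now let $m=3$, so that $\cos s=-\frac14$ and $1.823<s<1.824$. We need two elementary estimates.

**4.4.1. Lemma.** *We have $-\chi'\ge0.188$ on $[s,2s]$.*

*Proof.* The function $\Psi=N^2(-\chi'-0.188)$ vanishes at $s$, and
$$\Psi'=N\cdot(\chi-\cos\ell-0.376\,\ell).$$
From $\operatorname{sinc}r=\int_0^1\cos(r\theta)\,d\theta$ we get $|\operatorname{sinc}'|\le\frac12$ and $|\operatorname{sinc}''|\le\frac13$, and also $\operatorname{sinc}''\le0$ on $[0,\pi/2]$. The product formula for $\chi$ then gives $\chi''\le\frac14(\frac13+\frac12)<\frac14$.

Since $\cos\ell\le-\frac14$ on $[s,2s]$, the second factor of $\Psi'$ is concave. Its value at $s$ exceeds $0.09$. So $\Psi$ first increases and then possibly decreases, and it remains to check the right endpoint:
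$$-\chi'(2s)=\frac{2}{3s^2}\Big(\frac5{6s}+\frac{\sqrt{15}}8\Big)>0.188 .\qquad∎$$

**4.4.2. Lemma.** *Let $g(\rho)=1-\rho\cot\rho$. For $t\le s/2$ we have $\rho<2$ and $\tau\, g(\rho)\,a\le3.1\,a_0$.*

*Proof.* Define $\rho_*$ by $\cos\rho_*=-\cos(t-s/2)/\sqrt6$. This is the function $\rho$ for the equilateral triangle of side $s$ in $\mathbb S^2$. Lemma 4.2.1 gives $\frac{d^2}{dt^2}\cos\rho+\cos\rho\le0$. Since $s<\pi$, Sturm comparison on $[0,s]$ yields
$$\rho\le\rho_*\le\rho_*(s/2)<1.992.$$

By (3), $\frac d{dt}(a\sin\rho)\le-a\cos\rho$. Equality holds for the spherical triangle, where $a=1-\dot\rho_*$ starts at $\frac23$. Integrating, and using $-\cot\rho\le-\cot\rho_*$, we obtain
$$a\sin\rho\le\tfrac32\,a_0\,(1-\dot\rho_*)\sin\rho_* .$$
The functions $g$ and $g/\sin$ have nonnegative Taylor coefficients, so they are increasing and convex on $(0,\pi)$. In particular,
$$g(\rho)\,a\le\tfrac32\,a_0\,(1-\dot\rho_*)\,g(\rho_*).$$

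On $[0,s/2]$, the function $\ddot\rho_*=(1-\dot\rho_*^2)\cot\rho_*$ decreases. So $\dot\rho_*$ is concave there, going from $\frac13$ to $0$. With $\theta=t/s$, this implies
$$\tfrac32(1-\dot\rho_*)\le1+\theta,\qquad \rho_*\le s+4\theta(1-\theta)\big(\rho_*(s/2)-s\big).$$
For the second inequality, note that the left side minus the right side has a concave derivative, which vanishes at $s/2$ and has integral zero. This derivative is therefore first nonpositive and then nonnegative.

We have $g(s)=1+s/\sqrt{15}<1.471$ and $g(\rho_*(s/2))=1+\rho_*(s/2)/\sqrt5<1.891$. By convexity, $g(\rho_*)\le1.471+1.68\,\theta(1-\theta)$. Therefore
$$\tau g(\rho)a\le a_0\,s(1-\theta^2)\big(1.471+1.68\,\theta(1-\theta)\big)\le a_0\,s\big(1.471+1.68\,\theta-3.151\,\theta^2\big).$$
The last quadratic is at most $1.695$, and $1.695\,s<3.1$. ∎

**4.4.3.** *Proof of (2).* Put $e=\frac12-x$. We must show that
$$a_0\ge e\,\frac{3+x}{3-x}.\tag{8}$$
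Suppose that (8) fails. Then $e>0$, and $e\le\frac56$ by (7). We work on $[0,T]$ with $T=0.85$. Note that $T<s/2\le t_1$, since $\dot\ell\ge-2$.

*A lower bound for $\Gamma$.* We have $\Gamma(0)=s^2e$. The second inequality of (3) and Lemma 4.4.2 give
$$\dot\Gamma\ge-\tau g(\rho)\,a\,q\ge-3.1\,a_0\,q .$$
Lemma 4.2.1 also gives $\rho^2\le s^2-2sxt+t^2$. Hence
$$\int_0^tq=t+\rho-s\le t\Big(1-x+\frac t{2s}\Big)\le t\,(1.235-x).$$
Furthermore,
$$1.26\,(3-x)-(3+x)(1.235-x)=x^2+0.505\,x+0.075>0 .$$
Together with the failure of (8), these inequalities yield
$$\Gamma(t)\ge e\,(s^2-3.906\,t)\ge s^2e\,(1-t/T).$$
By Lemma 4.4.1, we conclude that $\chi'\,\Gamma\le-c_0(1-t/T)$, where $c_0=0.188\,s^2e$.

*The correction term.* Put $\Lambda(t)=\int_0^t\rho^{-1}$ and
$$\eta(t)=\frac{\exp\Lambda(t)}{\tau}\int_t^Tc_0\Big(1-\frac{t'}T\Big)\frac{\exp(-\Lambda(t'))}{\rho(t')}\,dt'.$$
Then $\eta(T)=0$ and $\ell\eta-\rho\tau\dot\eta=c_0(1-t/T)$. Since $\rho\ge s-T$,
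$$0\le\eta\le\frac{c_0(T-t)^2}{2T\tau(s-T)}\le\frac{c_0T}{2s(s-T)}<\frac18<\frac5{12s^2}=\chi(2s)\le\chi(\ell).$$
So (6) applies and shows that $L_{\chi-\eta}$ is nonincreasing on $[0,T]$. By Lemma 4.3.3,
$$L_{\chi-\eta}(0)\ge L_\chi(T)\ge0.\tag{9}$$

*Conclusion.* Integrating by parts and using $\Lambda(t)\ge t/2$, we find
$$\eta(0)\ge\frac{c_0}{sT}\int_0^T\big(1-\exp(-t/2)\big)\,dt>0.185\,\frac{c_0}s>0.063\,e>\frac e2\,\chi(2s).$$
Thus (9) gives
$$\tfrac{15}{16}\,a_0+\tfrac5{12}\big(1-\tfrac e2\big)\,b_0\ge\tfrac58 .$$
Substituting $b_0=1+x-a_0$ turns this into $(6-2x)\,a_0\ge(1-2x)(3+x)$, which is (8). This contradiction completes the proof of Theorem 4.1.1. ∎

## 5. Critical radii and Gromov–Hausdorff estimates

### 5.1. Homotopical radii

**5.1.1. Theorem.** *Let $M$ be a closed connected Riemannian manifold whose universal cover $X$ has type $m$. Then*
$$\mathrm{Rad}_{\rm htpy}(M)\ge\min\{\zeta_m/2,\ \mathrm{sys}(M)/6\}.$$

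*Proof.* The injectivity radius of $M$ is at least $\min\{\pi,\mathrm{sys}(M)/2\}$. By Proposition 2.3.2, it suffices to exclude held configurations of size $d<\min\{\zeta_m,\mathrm{sys}(M)/3\}$. The triangles of such a configuration have perimeter less than $\mathrm{sys}(M)$, so it lifts to a held configuration in $X$.

Multiply distances in $X$ by $\zeta_m/d>1$. The configuration now has size $\zeta_m$, and curvatures are multiplied by $(d/\zeta_m)^2<1$. The rescaled space still has type $m$. Lemma 3.2.1, applied before rescaling, gives the strict inequality
$$2\,\mathbb EK<1+(m-2)\,\mathbb Ex^2\tag{10}$$
for the rescaled curvature.

Theorem 4.1.1 applies to every pair $v_i,v_j$, and $\mathbb Ex=|\sum\mu_iv_i|^2=0$. For $m\ge4$, the average of (1) contradicts (10). For $m=3$, inequality (2) expands to
$$3K\ge\tfrac32(1+x^2)-4x+x(x^2+K).$$
By Lemma 3.2.2, its average also contradicts (10). ∎

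**5.1.2.** *Proof of Theorem 2.* Theorem 5.1.1 is the lower bound. For the upper bound, apply Lemma 2.2.1 with $B$ a point. The essential sphere of §3.1.2 becomes null-homotopic in $\mathrm U_r(M)$ for $r>\zeta_m/2$. A shortest noncontractible loop does so for $r>\mathrm{sys}(M)/6$, because $\zeta_1=2\pi/3$. ∎

### 5.2. Filling radii

**5.2.1.** *Proof of Theorem 1.* Theorem 2 gives $\mathrm{Rad}_{\rm fill}(G)\ge\mathrm{Rad}_{\rm htpy}(G)=\zeta_3/2$.

The subgroup $S=\mathrm{SU}(2)$ of §3.1.2 is a unit sphere, and it acts freely on $G$ by right multiplication with $1$-Lipschitz orbit maps. Its class generates an infinite cyclic summand of $\pi_3(G)=\mathrm H_3(G;\mathbb Z)$. So some integral class restricts to a generator on $S$. By Lemma 2.2.2, the class $[G]$ vanishes in $\mathrm U_r(G)$ for $r>\zeta_3/2$, over any ring. ∎

**5.2.2.** *Proof of Theorem 3.* All lower bounds follow from Theorem 2 after rescaling.

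(1) Let $M=\mathrm{SU}(2n)/\mathrm{Sp}(n)$. The integral Pontryagin ring of $\mathrm{SU}(2n)$ is exterior on classes $b_3,b_5,\dots,b_{4n-1}$. As a module over it, $\mathrm H_*(M;\mathbb Z)$ is the quotient algebra $\Lambda(b_5,b_9,\dots,b_{4n-3})$ [MT91]. The sphere of §3.1.2 represents $\pm b_5$. Hence $[M]$ is the image of $\pm(b_9\cdots b_{4n-3})\times[\mathbb S^5]$ under the action map $\mathrm{SU}(2n)\times\mathbb S^5\to M$. Now apply Lemma 2.2.1.

(2) For $\mathrm U(n)$, the largest curvature is $\frac12$ and a shortest noncontractible loop is the subgroup $\mathrm U(1)$, of length $2\pi$. For $\mathrm{SO}(n)$, the largest curvature is at most $\frac14$ and such a loop is $\mathrm{SO}(2)$, of length $2\sqrt2\,\pi$. In both cases the systole realizes the minimum in Theorem 2. These circles are detected by $\mathrm H^1(\mathrm U(n);\mathbb Z)$ and $\mathrm H^1(\mathrm{SO}(n);\mathbb F_2)$, so Lemma 2.2.2 gives the matching upper bounds.

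(3) The fibres of $\mathrm L^n_p\to\mathbb{CP}^n$ have length $4\pi/p=\mathrm{sys}(\mathrm L_p^n)$, and again the systole realizes the minimum. A fibre generates the fundamental group, so it is detected by $\mathrm H^1(\mathrm L^n_p;\mathbb F_p)$. The image of the transfer is the whole homology in odd degrees. By Lemma 2.2.2, it vanishes in $\mathrm U_r(\mathrm L^n_p)$ for $r>2\pi/(3p)$. ∎

### 5.3. An estimate from an odd prime operation

Give $\mathrm{Sp}(2)$ its bi-invariant metric of largest curvature 1, and give $\mathbb S^3\times\mathbb S^7$ the Riemannian product metric. These manifolds have the same dimension, the same integral cohomology ring, and the same diameter $\sqrt2\,\pi$.

**Corollary.** $d_{\rm GH}\big(\mathrm{Sp}(2),\,\mathbb S^3\times\mathbb S^7\big)\ge\frac14\arccos(-\frac14)$.

*Proof.* The operation $\mathrm P^1\colon \mathrm H^3(-;\mathbb F_3)\to \mathrm H^7(-;\mathbb F_3)$ is nonzero on $\mathrm{Sp}(2)$ [MT91] and zero on the product. By Theorem 5.1.1, its persistent image is constant and nonzero on $(0,\zeta_3)$ for the first space. For the second space, which has type 7, it vanishes on $(0,\zeta_7)$.

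Since $\zeta_7>\zeta_3/2$, the interleaving distance between these two modules is at least $\zeta_3/2$. By the stability theorem [MZ25, Theorem 3], that distance is at most $2\,d_{\rm GH}$. ∎
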